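\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\numberwithin{equation}{section}

\def\A{\mathcal A}
\def\C{\mathcal C}

\begin{document}

\title{Unconditional bases and the weak fixed point property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a real Banach space with a 1-suppression unconditional basis in which some weakly compact convex set admits a nonexpansive self-map without fixed points. This gives a negative answer to the question, open since Lin's work of 1985, whether every Banach space with an unconditional basis has the weak fixed point property. In particular the property follows neither from the non-strict Opial condition nor from being isomorphic to an asymptotically unconditional space.
\end{abstract}

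\maketitle

\section{Introduction}

All Banach spaces below are real. A Banach space $X$ has the {\it weak fixed point property} if every nonexpansive self-map of a nonempty weakly compact convex subset of $X$ has a fixed point. Alspach \cite{Alspach} showed that $L_1$ fails this property. In 1985 Lin \cite{Lin} proved that it holds if $X$ has a basis with unconditional constant less than $(\sqrt{33}-3)/2$. He also proved it for superreflexive spaces with a {\it 1-suppression unconditional} basis, that is, a basis whose coordinate projections onto arbitrary sets of indices are contractions. It has remained open whether an unconditional basis alone suffices, even when the basis is 1-suppression unconditional.

The isometric side of this problem is closely tied to asymptotic unconditionality. Following Cowell and Kalton \cite{CK}, a separable space $X$ has {\it property $(au)$} if $\|x+x_\alpha\|-\|x-x_\alpha\|\to0$ for all $x\in X$ and all bounded weakly null nets $(x_\alpha)$; the sequential version is the property WORTH of Sims \cite{Sims}. The same requirement for weak$^*$-null sequences in $X^*$ is {\it property $(au^*)$}. It is proved in \cite{CK} that $(au^*)$ characterizes the spaces which embed almost isometrically into spaces with shrinking 1-unconditional bases. Fetter and Gamboa de Buen \cite{FG} deduced that $(au^*)$ implies the weak fixed point property. The embedding theorem has an isomorphic counterpart, due in the reflexive case to Johnson and Zheng \cite{JZ}, and one would like to know whether the fixed point theorem has one too.

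Recent results have pointed towards a positive answer. The preprint \cite{OpenAI} establishes the fixed point property for all reflexive spaces. Barroso \cite{Barroso} proves the weak fixed point property for all spaces isomorphic to subspaces of $c_0$ or $c_0(\ell_1)$. He notes that an extension of \cite{OpenAI} gives it for spaces with an unconditional basis and no copy of $c_0$, obtains a further partial result for 1-suppression unconditional bases, and raises the general question again.

We show that the answer is negative. Our main result (Theorem \ref{main}) is that there is a Banach space with a 1-suppression unconditional basis which fails the weak fixed point property. This space is within Banach-Mazur distance $2$ of a space with a 1-unconditional basis, and hence of a space with $(au)$. It also satisfies the non-strict Opial condition.

The starting point is the map used by Lim \cite{Lim} in $\ell_1$: given a nonnegative vector of mass at most one, put the missing mass on a new coordinate. This is an isometry for Bynum's norm $\sup_E|\sum_{i\in E}v_i|$ \cite{Bynum}, but its domain is only weak$^*$-compact. To obtain weak compactness we restrict the sets $E$ to a family of Tsirelson type. The total mass is then no longer continuous, so before completing the mass we must discard the part of the vector which the new norm does not see. The heart of the paper is Theorem \ref{filter}, which does this by a nonlinear map with Lipschitz constant arbitrarily close to one. The remaining error is absorbed by working in a $c_0$-sum in which each coordinate is computed from the next one.

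The family of sets is introduced in \S2. Theorem \ref{filter} is proved in \S5 using two finite-dimensional constructions from \S3 and \S4. The counterexample is in \S6.

\section{A family of sets of Tsirelson type}

Let $\Omega=\mathbb N\times\{0,1,2,\ldots\}$. We call $k$ the {\it position} and $d$ the {\it height} of $(k,d)$, and put $\sigma(k,d)=(k,d+1)$. For $I\subset\mathbb N$ let $\Omega_I$ be the set of points with position in $I$; the notations $\Omega_n$, $\Omega_{\ge n}$ and so on have the obvious meaning. If $v$ is a summable or nonnegative function on $\Omega$ we write
$$ v(E)=\sum_{e\in E}v(e),\qquad v_I=v1_{\Omega_I},\qquad v(I)=v(\Omega_I).$$
All constants implicit in the notation $O(\cdot)$ are absolute.

Let $\Theta(q)=\lceil\exp\exp\exp q\rceil$, and define $f(1)=4$ and $f(n+1)=\Theta(f(n))^2$. Then
\begin{equation}\label{growth} f(n)\ge4^n,\qquad f(n+1)\ge 3^{f(n)}f(n)^2\,\Theta(f(n)).\end{equation}
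Let $\A$ be the smallest family of subsets of $\Omega$ which contains the empty set and obeys the following rule: if
$$A\subset\Omega_{\ge n},\qquad A\setminus\Omega_n\subset\sigma(A_1\cup\cdots\cup A_{f(n)}),\qquad A_1,\ldots,A_{f(n)}\in\A,$$
then $A\in\A$. In this situation we call $n$ a {\it root} of $A$. The definition imitates the norming functionals of Tsirelson's space \cite{FJ}, with $\sigma$ in place of the factor $\frac12$.

The family $\A$ is hereditary, it contains each $\Omega_n$, and each of its members involves only finitely many positions. If $A$ has root $n\le n'$ then $A\cap\Omega_{\ge n'}$ has root $n'$. Let $\A_m$ be the family of unions of $m$ members of $\A$, with $\A_0=\{\emptyset\}$. Then
\begin{equation}\label{union} \sigma B\cap\Omega_{\ge n}\in\A,\qquad B\in\A_{f(n)}.\end{equation}
We define
$$\|v\|_\A=\sup_{A\in\A}|v|(A).$$

\begin{Lem}\label{tree} Suppose $A\in\A$ has root $n$. There is a finite rooted tree whose vertices are labelled by integers, starting with $n$ and strictly increasing along branches, such that:\newline
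(i) If $(k,d)\in A$ then some vertex of depth at most $d$ has label $k$.\newline
(ii) For each $j$, at most $f(j)^2$ edges start at vertices with label $j$.
\end{Lem}

\begin{proof} In the rule above replace $A_i$ by $A_i\cap\sigma^{-1}(A)\cap\Omega_{>n}$ and discard the empty sets. Each remaining set has a root greater than $n$, and we attach the trees of these sets to a vertex labelled $n$. The recursion ends because the positions in $A$ are bounded, and (i) is clear. A vertex labelled $j$ has at most $f(j)$ children. By induction the number of vertices with label at most $j$ is at most $\prod_{i<j}(1+f(i))\le f(j)$, which gives (ii).\end{proof}

When a finite set $F\subset\Omega$ is understood, $\C$ will denote the convex hull in $\mathbb R^F$ of $\{1_A:\ A\in\A,\ A\subset F\}$. Since $\A$ is hereditary, $0\le G'\le G\in\C$ implies $G'\in\C$. By duality, $g\in\mathbb R^F$ satisfies $|\langle g,v\rangle|\le R\|v\|_\A$ for all $v\in\mathbb R^F$ if and only if $|g|\in R\,\C$.

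\begin{Lem}\label{sample} Suppose $0\le G\le1$, $G\in R\,\C$, $\epsilon>0$ and $m\ge R/\epsilon$. Then $G/(1+\epsilon)$ is a convex combination of indicators of members of $\A_m$.\end{Lem}

\begin{proof} Write $G/R=\mathbb E1_A$ for a random $A\in\A$ and let $B$ be the union of $m$ independent copies of $A$. Since $1-(1-x)^m\ge mx/(1+mx)$ on $[0,1]$, we have $\mathbb E1_B\ge G/(G+\epsilon)\ge G/(1+\epsilon)$. The result follows because $\A_m$ is hereditary.\end{proof}

Let $\overline\A$ be the closure of $\A$ in $\{0,1\}^\Omega$. Let $p_k$ be the probability vector on $\Omega_k$ given by $p_k(k,d)=2^{-d-1}$. The next Lemma will be our source of weak compactness.

\begin{Lem}\label{tails} Let $\mathcal Z$ be the set of functions $z=\sum_k\xi_kp_k$ with $\xi_k\ge0$ and $\|z\|_\A\le2$. Then:\newline
(i) $\lim_{n\to\infty}\|z_{\ge n}\|_\A=0$ for each $z\in\mathcal Z$.\newline
(ii) $\lim_{n\to\infty}\sup_{z\in\mathcal Z}z(A\cap\Omega_{\ge n})=0$ for each $A\in\overline\A$.
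\end{Lem}

\begin{proof} Notice that $z(\sigma E)=\frac12z(E)$ for all $E\subset\Omega$.

(i) If this fails there is $c>0$ so that for every $n$ we can find disjoint $A_1,\ldots,A_n\in\A$ inside $\Omega_{\ge n}$ with $z(A_i)\ge c$. By \eqref{union} this gives $nc/2\le2$ for all $n$, a contradiction.

(ii) If a sequence in $\A$ converges to a nonempty set then its roots are eventually bounded. Passing to a subsequence, we see that every $A\in\overline\A$ is contained in a set $\Omega_n\cup\sigma(A_1\cup\cdots\cup A_{f(n)})$ with $A_i\in\overline\A$. Applying this $r$ times gives $B_1,\ldots,B_m\in\overline\A$ so that $A\cap\Omega_{\ge n}\subset\sigma^r(B_1\cup\cdots\cup B_m)$ for large $n$. If also $f(n)\ge m$ then $B=\sigma(B_1\cup\cdots\cup B_m)\cap\Omega_{\ge n}$ belongs to $\overline\A$ by \eqref{union}. By Fatou's lemma $z(B)\le2$, and so $z(A\cap\Omega_{\ge n})\le z(\sigma^{r-1}B)\le2^{2-r}$ for all $z\in\mathcal Z$.\end{proof}

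\section{Almost monotone maps}

For a countable set $F$ let $\Delta(F)=\{u\in\ell_1(F):\ u\ge0,\ \|u\|_1\le1\}$. We say that $\Phi:\Delta(F)\to\ell_1(F')$ is {\it $\delta$-monotone} if
$$-\delta\|u'-u\|_1\le(\Phi u'-\Phi u)(E)\le(1+\delta)\|u'-u\|_1,\qquad u\le u',\ E\subset F'.$$
Comparing two vectors with their minimum shows that such a map is $(1+2\delta)$-Lipschitz for the $\ell_1$-norms. A linear map $J$ is $\delta$-monotone if and only if $-\delta\le J^*g\le1+\delta$ whenever $0\le g\le1$.

Suppose $F,F'$ are finite and $\Phi$ is Lipschitz. By a {\it slope} of $\Phi$ we mean an element of the closed convex hull of its derivatives at interior points of differentiability. For all $u,u'\in\Delta(F)$ there is a slope $J$ with $\Phi u-\Phi u'=J(u-u')$. This holds for almost all pairs by Rademacher's theorem and integration along segments, and then for all pairs by compactness. Hence if $u=u(s)$ is a Lipschitz curve, then for almost every $s$ we have $\frac d{ds}\Phi u=J\dot u$ for some slope $J$. Dots will always denote derivatives in $s$.

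Slopes inherit $\delta$-monotonicity and all Lipschitz estimates from $\Phi$. It follows that the composition of a $\delta$-monotone and a $\delta'$-monotone map is $(\delta+\delta'+2\delta\delta')$-monotone. To check that a Lipschitz map $\Phi$ is $\delta$-monotone, it suffices to show that $-\delta\le\frac d{ds}(\Phi u)(E)\le1+\delta$ almost everywhere along each segment on which $\dot u$ is a unit coordinate vector.

We now describe a way of removing prescribed amounts of mass from intervals. Let $F$ be a finite set each of whose elements has a position in $\{1,\ldots,M\}$; intervals will be nonempty intervals of positions. Let $0<\tau<1$. We measure vectors $v\ge0$ by a function $\nu$ of one of two kinds:

\smallskip\noindent
(A) $\nu(v)=\|v\|_1$.

\smallskip\noindent
(B) $F\subset\Omega$ and $\nu(v)=\max_{G\in\C}\langle\phi(G),v\rangle$, where
$$\phi(x)=\frac{\log(1+Lx)}{\log(1+L)},\qquad L=\exp(\tau^{-2}).$$

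In both cases $\nu$ is monotone and subadditive. In case (B), $\phi$ is concave and $x\le\phi(x)\le\min(1,Lx)$ on $[0,1]$, so that
\begin{equation}\label{nu1} \|v\|_\A\le\nu(v)\le\min(\|v\|_1,L\|v\|_\A).\end{equation}
Since $\phi(x)\le\phi(L^{-\tau}x)+\tau$ we also have
\begin{equation}\label{nu2} \langle G,v\rangle\le\langle\phi(G),v\rangle\le\nu(v)+\tau,\qquad v\in\Delta(F),\ 0\le G\le1,\ G\in L^\tau\C.\end{equation}

Fix an enumeration of all the intervals. Let $u\in\Delta(F)$ and let $\mu=(\mu_I)$ be nonnegative numbers indexed by the intervals, with $\|\mu\|_1\le1$. Start with $y=u$, take the intervals $I$ in turn, and multiply the part $y_I$ of the current vector by $e^{-t_I}$, where
$$ t_I=\frac{\mu_I}{\nu(y_I)+\tau}.$$
Denote the final vector by $P_\mu u$. It is obtained by multiplying $u$ at each position $k$ by $b_k=\exp(-\sum_{I\ni k}t_I)$, and it is a Lipschitz function of $(u,\mu)$.

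\begin{Lem}\label{damp} Let $v=P_\mu u$. Then:\newline
(i) $\|u-v\|_1\le\|\mu\|_1$ in case (A), and $\|u-v\|_\A\le\|\mu\|_1$ in case (B).\newline
(ii) For every position $j$,
$$\sum_{I=[l,k]\ni j}\frac{b_k\mu_I}{\nu(u_I)+\tau}\le1.$$
If $(u,\mu)$ moves along a Lipschitz curve then the following hold for almost every $s$:\newline
(iii) In case (A), $\|\dot v-J\dot u\|_1\le\|\dot\mu\|_1$ for some $0$-monotone linear map $J$.\newline
(iv) In case (B), whenever $0\le g\le1$ and $g\in R\,\C$ with $R+1/\tau\le L^\tau$, there is $g'\in L^2\C$ with $0\le g'\le1$ and
$$|\langle g,\dot v\rangle-\langle g',\dot u\rangle|\le\|\dot\mu\|_1.$$
\end{Lem}

\begin{proof} (i) The step for $I$ removes at most $t_Iy_I$, and $t_I\nu(y_I)\le\mu_I$.

(ii) For $k\ge j$ let $a_k=\sum_{l\le j}\mu_{[l,k]}/(\nu(u_{[l,k]})+\tau)$. Since $y\le u$ throughout, $b_k\le\exp(-\sum_{k'\ge k}a_{k'})$. Hence $\sum_ka_kb_k\le\int_0^\infty e^{-x}dx=1$.

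For (iii) and (iv) take $s$ at which all the intermediate quantities are differentiable. Consider the step for $I$ and write $t=t_I$. The derivative of $\nu(y_I)$ is $\langle h,\dot y_I\rangle$, where $h=1$ in case (A) and $h=\phi(H)$ for a maximizing $H\in\C$ in case (B). Thus the step leaves $\dot y$ unchanged outside $I$ and replaces $\dot y_I$ by
\begin{equation}\label{step} e^{-t}\dot y_I+\big(te^{-t}\langle h,\dot y_I\rangle-e^{-t}\dot\mu_I\big)\frac{y_I}{\nu(y_I)+\tau}.\end{equation}
As $e^{-t}+te^{-t}\le1$, this gives (iii).

For (iv) we pull $g$ back through the steps, beginning with the last. We claim that the current functional, still called $g$, always satisfies $0\le g\le\phi(G)$ for some $G$ with $0\le G\le1$ and $G\in(R+\sum t_I)\C$, where the sum is over the steps already treated. Initially we take $G=g$. Since $\sum t_I\le1/\tau$, \eqref{nu2} shows that at the next step
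$$c=\frac{\langle g,y_I\rangle}{\nu(y_I)+\tau}\in[0,1].$$
By \eqref{step} the term involving $\dot\mu_I$ contributes at most $|\dot\mu_I|$ in absolute value. The new functional is unchanged outside $I$, and on $I$ it is
$$ e^{-t}g+te^{-t}c\,\phi(H)\le\phi(e^{-t}G+te^{-t}H),$$
by concavity and $\phi(0)=0$. Replacing $G$ on $I$ by $e^{-t}G+te^{-t}H\le\min(1,G+tH)$ proves the claim. The final functional $g'$ satisfies $g'\le LG\in L^2\C$.\end{proof}

\section{Assigning scales}

Fix integers $1\le N\le M$ and $D\ge0$, and let
\begin{align*} F&=\{(k,d)\in\Omega:\ N\le k\le M,\ d\le D\},\\ \hat F&=\{(l,k,d):\ (k,d)\in F,\ N\le l\le k\}.\end{align*}
A triple $(l,k,d)$ has {\it position} $k$, {\it scale} $l$ and {\it window} $[l,k]$. For $W\in\mathbb R^{\hat F}$ we write $W\langle I\rangle$ for the sum of $W$ over the triples whose window equals $I$.

Given $u\in\Delta(F)$ we will attach a random scale to each point of $F$. Roughly, a point has scale at most $n$ when it belongs to a significant set with root $n$. Let $\lambda_n=1/f(n+1)$. Let $\chi_n(x)$ be $0$ for $x\le\lambda_{n+1}$, $1$ for $x\ge\lambda_n$, and affine in $\log x$ in between. By \eqref{growth}, $0\le\chi_n'(x)\le4^{-n}/x$. For $r\ge1$ and $x\ge0$ let $Z_r(x)$ be a random variable with values in $\{N+r-1,N+r,\ldots\}\cup\{\infty\}$ such that
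$$\mathbb P(Z_r(x)\le n)=\chi_n(x),\qquad n\ge N+r-1.$$
Let $K_r(u)$ be the Markov operator on $\ell_1(\hat F)$ which fixes the triples with $d<r$ and, for $d\ge r$, replaces the scale $l$ by $\min(l,Z_r(x))$ with $x=u([l,k])$. The transition law is constant for $x\le\lambda_M$. At most one of the $\chi_n$ varies at a time, so the derivative of this law in $x$ has $\ell_1$-norm at most
\begin{equation}\label{kernel} 2\epsilon_r^2/x,\qquad\text{where }\epsilon_r=2^{1-N-r}.\end{equation}
Let $\iota:\mathbb R^F\to\mathbb R^{\hat F}$ move the mass at $(k,d)$ to $(k,k,d)$, and put
$$H_u=K_1(u)K_2(u)\cdots K_D(u)\,\iota.$$
Thus $(H_uv)(l,e)=v(e)\,\mathbb P(\ell_u(e)=l)$, where $\ell_u(e)$ is the final scale of the point $e\in F$.

\begin{Lem}\label{scales} Let $u\in\Delta(F)$ and $n\ge N$. Then:\newline
(i) If $A\subset F$ has root $n$, then $\ell_u(e)\le n$ almost surely for all $e\in A$ outside a set of $u$-mass at most $2^{1-N}$.\newline
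(ii) There is $B\in\A_{f(n+3)}$ such that $\sigma B$ contains every $e\in F\cap\Omega_{>n}$ with $\mathbb P(\ell_u(e)\le n)>0$.\newline
(iii) If $0\le v\le u$ then $\|H_uv-H_vv\|_1=O(2^{-N})$.
\end{Lem}

\begin{proof} (i) Take the tree of Lemma \ref{tree}. For each edge, with labels $j<j'$, discard the positions $k\ge j'$ for which $u([j',k])<\lambda_j$. The mass discarded is at most $\sum_{j\ge N}f(j)^2\lambda_j\le2^{1-N}$. Suppose $(k,d)\in A$ remains, and let $n=n_0<\cdots<n_h=k$ be the labels on a path from the root, with $h\le d$. Scales never increase, so the scale is at most $n_h$ before $K_h(u)$ is applied. Suppose it is at most $n_r$ before $K_r(u)$ is applied, where $1\le r\le h$. Then the window has mass at least $\lambda_{n_{r-1}}$, and $n_{r-1}\ge N+r-1$, so the new scale is at most $n_{r-1}$. This proves (i).

(ii) Let $U(n)$ be the set of $(k,d)\in F\cap\Omega_{\ge n}$ for which there are integers $k=l_0>l_1>\cdots>l_h\ge N$ with
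$$ h\le d,\qquad l_h\le n,\qquad u([l_{i-1},k])>\lambda_{l_i+1}\quad(1\le i\le h).$$
Listing the distinct values taken by the scale shows that the points in (ii) belong to $U(n)\setminus\Omega_n$.

By taking quantiles of $u$, choose a set $Q_n$ of at most $f(n+2)$ positions which meets every interval of mass greater than $\lambda_{n+1}$. If $(k,d)\in U(n)$ and $k>n$, we may shorten the chain so that $l_{h-1}>n$. Then $[l_{h-1},k]$ contains some $j\in Q_n$, and $(k,d-1)\in U(j)$. Hence
$$ U(n)\setminus\Omega_n\subset\sigma\Big(\bigcup_{j\in Q_n,\ j>n}U(j)\Big).$$
We deduce by backwards induction that $U(n)\in\A_4$. This is trivial for $n>M$. If it holds for all $j>n$, the union displayed belongs to $\A_{4f(n+2)}\subset\A_{f(n+3)}$. By \eqref{union}, $U(n)$ is then covered by $\Omega_n,\Omega_{n+1},\Omega_{n+2}$ and one further member of $\A$. This completes the induction, and the displayed union is the required set $B$. (Shifting the admissibility condition in this way is a familiar device for Tsirelson's space; compare \cite{CJT}.)

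(iii) Call $k$ bad if $v([l,k])<2^{-N}u([l,k])$ for some $l\le k$. Working from right to left, as in the one-sided maximal inequality, we can cover the bad positions by disjoint intervals of this kind. Their $v$-mass is therefore at most $2^{-N}$. For any other point in the support of $v$, \eqref{kernel} shows that the laws of $\ell_u$ and $\ell_v$ differ in $\ell_1$ by at most $\sum_r2\epsilon_r^2\log2^N=O(2^{-N})$.\end{proof}

A small mass lying in many nested windows may change the scales of a much larger mass, so we have no uniform Lipschitz bound for $u\mapsto H_uu$. We repair this by letting each triple remove a little mass from its own window.

\begin{Prop}\label{Sigma} There is an $O(2^{-N})$-monotone map $\Sigma:\Delta(F)\to\Delta(\hat F)$ such that $\Sigma v\le H_vv$ and
$$\|\Sigma v-H_uv\|_1=O(2^{-N}),\qquad 0\le v\le u\in\Delta(F).$$
\end{Prop}

\begin{proof} We apply Lemma \ref{damp} on $\hat F$, in case (A), with $\tau=\lambda_M$. Given $u$, let $W_{D+1}=\iota u$. For $r=D,\ldots,1$ define
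$$ W_r=K_r(u)P_{\mu^r}W_{r+1},\qquad \mu^r_I=\epsilon_rW_{r+1}\langle I\rangle,$$
and put $\Sigma u=W_1$. This map is Lipschitz, $\Sigma u\le H_uu$, and $\|H_uu-\Sigma u\|_1\le\sum_r\epsilon_r$ by Lemma \ref{damp} (i). Together with Lemma \ref{scales} (iii) this gives the displayed estimate.

Now let $\dot u$ be a unit coordinate vector, with position $j$. Only the windows containing $j$ change in mass. The $W_{r+1}$-mass of the positions in an interval $I$ is at most $u(I)$. So \eqref{kernel} and Lemma \ref{damp} (ii) give
$$\Big\|\Big(\frac d{ds}K_r(u)\Big)P_{\mu^r}W_{r+1}\Big\|_1\le\sum_{I=[l,k]\ni j}\frac{4\epsilon_r^2\,b_kW_{r+1}\langle I\rangle}{u(I)+\tau}\le4\epsilon_r.$$
Let $a_r$ be the $\ell_1$-distance from $\dot W_r$ to $\Delta(\hat F)$. Then $a_{D+1}=0$, and by Lemma \ref{damp} (iii),
$$a_r\le a_{r+1}+\epsilon_r(1+a_{r+1})+4\epsilon_r.$$
Hence $a_1=O(2^{-N})$, as required.\end{proof}

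\section{Construction of filters}

Let $F\subset\Omega$ and $q\in\mathbb N$. We call $\beta:\Delta(F)\to\Delta(F)$ a {\it $q$-filter} if for all $u,u'\in\Delta(F)$:

\smallskip\noindent
(F1) $\beta u\le u$ and $\|u-\beta u\|_\A\le1/q$,

\noindent
(F2) $\beta$ is $1/q$-monotone,

\noindent
(F3) $\|\beta u-\beta u'\|_1\le\Theta(q)\|u-u'\|_\A$.

\begin{Thm}\label{filter} There is an integer $q_0$ such that for every $q\ge q_0$ there is a $q$-filter on $\Delta(\Omega)$.\end{Thm}

\begin{proof} It suffices to treat the finite sets $\Omega(M,D)=\{(k,d):\ k\le M,\ d\le D\}$, with $q_0$ independent of $M$ and $D$. Indeed an ultrafilter limit as $M=D\to\infty$ then defines $\beta$ on finitely supported vectors, and we extend it by continuity in $\ell_1$.

We fix $M$ and argue by induction on $D$, for all $q\ge q_0$ simultaneously. The case $D=-1$ is vacuous. Assume the result for $D-1$, and put
$$\epsilon=q^{-2},\quad \tau=\epsilon\exp(-\epsilon^{-2}),\quad L=\exp(\tau^{-2}),\quad\kappa=\frac\tau{12L},\quad N=\lceil\tau^{-4}\rceil.$$
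We will need finitely many inequalities between these numbers and absolute constants. Each holds for large $q$, and this determines $q_0$.

On the positions below $N$ we let $\beta$ be the identity, which adds at most $N$ to the constant in (F3). It remains to define $\beta$ on $\Delta(F)$, where $N\le M$ and $F$ is as in \S4. Each member of $\A$ contained in $F$ has a root $n\ge N$. Throughout the proof $\nu$ is the function of case (B).

\medskip
{\it Step 1: filters with a given root.} For $N\le n\le M$ let $\beta_n$ be an $f(n+4)$-filter on $\Delta(\Omega(M,D-1))$. Define $\gamma_n:\Delta(F)\to\Delta(F)$ as follows. On $\Omega_n$ let $\gamma_nv=v$; put
$$(\gamma_nv)(\sigma e)=\big(\beta_n(v_{>n}\circ\sigma)\big)(e),\qquad e\in\Omega(M,D-1)\cap\Omega_{>n};$$
and let $\gamma_nv$ vanish elsewhere. Then $\gamma_nv\le v$, the map $\gamma_n$ is $2^{-n}$-monotone, and
\begin{equation}\label{g1} (v-\gamma_nv)(\sigma B\cap\Omega_{\ge n})\le\frac m{f(n+4)},\qquad B\in\A_m.\end{equation}

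We claim that, independently of $n$,
\begin{equation}\label{g2} \|\gamma_nv-\gamma_nv'\|_1\le21\|v-v'\|_\A.\end{equation}
Let $J$ be a slope of $\beta_n$ and $|g|\le1$. Then $|J^*g|\le2$ and $|J^*g|\in f(n+5)\C$. By Lemma \ref{sample}, $\frac14|J^*g|$ is a convex combination of indicators of sets $B\in\A_{f(n+5)}$. For such $B$, \eqref{union} shows that $\sigma B\cap\Omega_{>n}$ is covered by $\Omega_{n+1},\ldots,\Omega_{n+4}$ and one more member of $\A$. Adding the contribution of $\Omega_n$ gives \eqref{g2}.

We also have
\begin{equation}\label{g3} (\gamma_nv-\gamma_{n+1}v)^+(\Omega_{>n})\le2^{-n}.\end{equation}
To see this put $v'=\gamma_{n+1}v$. By \eqref{g1} and (F3), the restrictions of $\gamma_nv$ and $\gamma_nv'$ to $\Omega_{>n}$ differ in $\ell_1$ by at most $\Theta(f(n+4))/f(n+5)\le2^{-n}$. Since $\gamma_nv'\le v'$, \eqref{g3} follows.

\medskip
{\it Step 2: a preliminary filter.} We construct $w:\Delta(F)\to\Delta(F)$ with $w(u)\le u$ and
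\begin{equation}\label{w} \|u-w(u)\|_\A\le3\kappa,\qquad\|w(u)-w(u')\|_1=O(\kappa^{-2})\|u-u'\|_\A.\end{equation}
Let
$$ a_k(u)=\max\{u(B\cap\Omega_{\le k})-\kappa m:\ m\ge0,\ B\in\A_m\}.$$
Then $0=a_{N-1}\le a_N\le\cdots\le a_M\le1$. Only $m\le1/\kappa$ matters in the maximum, so $|a_k(u)-a_k(u')|\le\kappa^{-1}\|u-u'\|_\A$. For $N\le l\le k+1$ put $\rho_{l,k}=\min(1,(a_k-a_{l-1})/\kappa)$. With $\gamma_{N-1}=0$, define at $e=(k,d)$
$$ w(u)(e)=\sum_{l=N}^k(\rho_{l,k}-\rho_{l+1,k})(\gamma_lu)(e)=\sum_{l=N}^k\rho_{l,k}(\gamma_lu-\gamma_{l-1}u)(e).$$
Clearly $0\le w(u)\le u$.

Since $\sum_l\max_k(\rho_{l,k}-\rho_{l+1,k})\le1/\kappa$, replacing each $\gamma_lu$ by $\gamma_lu'$ in the first sum changes the result in $\ell_1$ by at most $21\kappa^{-1}\|u-u'\|_\A$. Next, \eqref{g3} gives
$$\sum_{(k,d)\in F}\sum_{l=N}^k|\gamma_lu'-\gamma_{l-1}u'|(k,d)\le1+2\sum_{n\ge N}2^{-n}\le2.$$
So the second sum shows that then changing the coefficients $\rho_{l,k}$ costs at most $4\kappa^{-2}\|u-u'\|_\A$. This proves the Lipschitz estimate.

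Now let $A\subset F$ have root $n\ge N$. For $k\ge n$ we have
$$a_k\ge a_{n-1}+u(A\cap\Omega_{[n,k]})-\kappa.$$
Hence the points of $A$ with $a_k-a_{n-1}<\kappa$ have mass at most $2\kappa$. At each other point of $A$, the value of $w(u)$ is a convex combination of the values of $\gamma_lu$ with $n\le l\le k$. By \eqref{g1}, $(u-\gamma_lu)(A\cap\Omega_{\ge l})\le2^{-l}$ for $l\ge n$. Thus $(u-w(u))(A)\le2\kappa+2^{1-N}\le3\kappa$, and \eqref{w} is proved.

\medskip
{\it Step 3: random roots.} Let $\pi_u$ be the probability on $\{N,\ldots,M\}\cup\{\infty\}$ with $\pi_u(n)=w(u)(\Omega_n)$ for finite $n$. Let $\omega=(\omega_1,\ldots,\omega_N)$ be independent samples from $\pi_u$. If $n_1<\cdots<n_h$ are the finite values which occur and $n_{h+1}=M+1$, put
$$\Gamma_\omega v=\sum_{i=1}^h\gamma_{n_i}\big(v_{[n_i,n_{i+1})}\big).$$
Then $\Gamma_\omega v\le v$, the map $\Gamma_\omega$ is $2^{-N}$-monotone, and by \eqref{g2} it is $21N$-Lipschitz from $\|\cdot\|_\A$ to $\|\cdot\|_1$. For $0\le v\le u$ define
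$$ W(u,v)=\mathbb E\,\Sigma(\Gamma_\omega v)\in\Delta(\hat F).$$

Let $\mathcal L(u)$ be the set of triples whose window $I$ satisfies $\nu(u_I)\ge\tau/2$. We claim that
\begin{equation}\label{W1} \big\|(W(u,v)-H_uv)1_{\mathcal L(u)}\big\|_1\le L^{-4},\end{equation}
and that this remains true if $\omega_1$ is given any fixed value in the expectation.

By Proposition \ref{Sigma}, $\Sigma(\Gamma_\omega v)$ is within $O(2^{-N})$ of $H_u\Gamma_\omega v$, so we need only estimate the nonnegative vector $H_u(v-\Gamma_\omega v)$. If a triple has position in $[n_i,n_{i+1})$ and its window contains a sample, then its scale is at most $n_i$. By Lemma \ref{scales} (ii) and \eqref{g1}, all such triples together carry mass at most $\sum_if(n_i+3)/f(n_i+4)\le2^{1-N}$. On the other hand if $\nu(u_I)\ge\tau/2$ then \eqref{nu1} and \eqref{w} give
$$\pi_u(I)\ge\nu(w(u)_I)\ge\nu(u_I)-3\kappa L\ge\tau/4.$$
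So $I$ contains none of $\omega_2,\ldots,\omega_N$ with probability at most $(1-\tau/4)^{N-1}$. The total error is $O(2^{-N})+(1-\tau/4)^{N-1}\le L^{-4}$, and the claim follows.

Suppose now that $(u,v)$ moves along a Lipschitz curve with $0\le v\le u$. We show that almost everywhere
\begin{equation}\label{W2} \frac d{ds}W(u,v)=J\dot v+y,\qquad\|y1_{\mathcal L(u)}\|_1\le\epsilon\|\dot u\|_\A,\end{equation}
where $J$ is an $\epsilon$-monotone linear map of norm $O(N)$ from $\|\cdot\|_\A$ to $\|\cdot\|_1$. Here $J$ is an average of slopes of the maps $\Sigma\circ\Gamma_\omega$. The term $y$ comes from differentiating the law of $\omega$, and by symmetry
$$ y=N\sum_n\dot\pi_u(n)\,\mathbb E\,\Sigma(\Gamma_{(n,\omega_2,\ldots,\omega_N)}v),$$
where the sum includes $n=\infty$. Since $\sum_n\dot\pi_u(n)=0$, we may subtract $H_uv$ from each expectation. By the claim and \eqref{w},
$$\|y1_{\mathcal L(u)}\|_1=O(N\kappa^{-2}L^{-4})\|\dot u\|_\A\le\epsilon\|\dot u\|_\A.$$

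\medskip
{\it Step 4: definition of $\beta$ and proof of (F1).} Let $\theta(x)$ be $0$ for $x\le\tau/2$, $1$ for $x\ge\tau$, and affine in between. Let $\psi(x)$ be $0$ for $x\le\tau$, $1$ for $x\ge\epsilon$, and $\epsilon^2\log(x/\tau)$ in between. Given $u\in\Delta(F)$ put
$$\mu_I=\epsilon\,\theta(\nu(u_I))\,W(u,u)\langle I\rangle,\qquad v=P_\mu u,$$
and
$$(\beta u)(k,d)=\sum_{l=N}^k\psi\big(\nu(u_{[l,k]})\big)\,W(u,v)(l,k,d).$$
Then $\beta$ is Lipschitz, and $0\le\beta u\le\mathbb E\,\Gamma_\omega v\le u$.

Let $A\subset F$ have root $n\ge N$. Let $A'$ be the set of $e=(k,d)\in A$ such that $\ell_u(e)\le n$ almost surely and $u(A\cap\Omega_{[n,k]})\ge\epsilon$. By Lemma \ref{scales} (i), $u(A\setminus A')\le\epsilon+2^{1-N}$. If $(k,d)\in A'$ and $l\le n$ then $\nu(u_{[l,k]})\ge\epsilon$. Hence \eqref{W1} and Lemma \ref{damp} (i) give
$$(\beta u)(A)\ge v(A')-L^{-4}\ge u(A')-\epsilon-L^{-4}.$$
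Thus $\|u-\beta u\|_\A=O(\epsilon)\le1/q$.

\medskip
{\it Step 5: proof of (F2) and (F3).} Let $u$ move along a segment. All estimates below hold almost everywhere. We refer to the case in which $\dot u$ is a unit coordinate vector as the {\it coordinate case}, and then denote its position by $j$. By \eqref{nu1} we always have $|\frac d{ds}\nu(u_I)|\le L\|\dot u\|_\A$. In the coordinate case this derivative lies in $[0,1]$ and vanishes unless $j\in I$.

We first show that
\begin{equation}\label{mu} \|\dot\mu\|_1=O(L^2)\|\dot u\|_\A,\quad\text{and}\quad\|\dot\mu\|_1=O(\epsilon)\text{ in the coordinate case.}\end{equation}
The factor $\theta$ vanishes outside $\mathcal L(u)$. So by \eqref{W2}, differentiating $W(u,u)$ contributes $O(N)\|\dot u\|_\A$ in general and $O(\epsilon)$ in the coordinate case. Differentiating $\theta$ contributes $O(L/\tau)\|\dot u\|_\A$ in general. In the coordinate case it contributes at most $2\epsilon/\tau$ times
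\begin{equation}\label{short} \sum\{W(u,u)\langle I\rangle:\ j\in I,\ \nu(u_I)\le\tau\}.\end{equation}
If this sum is nonempty, let $k$ be the largest right endpoint which occurs and let $E=F\cap\Omega_{[j,k]}$. Then $\nu(u1_E)\le\tau$, and the sum is at most $\mathbb E(\Gamma_\omega u)(E)$. As $\Gamma_\omega(u-u1_E)$ vanishes on $E$, we have $(\Gamma_\omega u)(E)=\langle J_\omega^*1_E,u1_E\rangle$ for some slope $J_\omega$ of $\Gamma_\omega$. The function $\frac12|J_\omega^*1_E|$ is at most $1$ and belongs to $21N\C\subset L^\tau\C$. By \eqref{nu2} the sum \eqref{short} is therefore at most $4\tau$. This proves \eqref{mu}.

Now fix any $E\subset F$. We have $(\beta u)(E)=\langle g,W(u,v)\rangle$, where
$$g(l,k,d)=\psi\big(\nu(u_{[l,k]})\big)1_E(k,d).$$
By \eqref{W2},
\begin{equation}\label{three} \frac d{ds}(\beta u)(E)=\langle\dot g,W(u,v)\rangle+\langle g,y\rangle+\langle J^*g,\dot v\rangle.\end{equation}

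The first term is always at most $(L/\tau)\|\dot u\|_\A$ in absolute value. In the coordinate case its absolute value is at most
$$\epsilon^2\sum_{I\ni j,\ \nu(u_I)\ge\tau}\frac{W(u,v)\langle I\rangle}{\nu(u_I)}.$$
Write $v=bu$, with $b$ depending only on position as in \S3. Then $H_uv=bH_uu$, so by \eqref{W1} the vectors $W(u,v)$ and $bW(u,u)$ differ on $\mathcal L(u)$ by at most $2L^{-4}$ in $\ell_1$. For the windows in the sum we have $W(u,u)\langle I\rangle=\mu_I/\epsilon$. By Lemma \ref{damp} (ii) the first term is thus bounded by
$$2\epsilon\sum_{I=[l,k]\ni j}\frac{b_k\mu_I}{\nu(u_I)+\tau}+\frac{2\epsilon^2}{\tau L^4}\le3\epsilon.$$

The second term in \eqref{three} is at most $\epsilon\|\dot u\|_\A$ in absolute value, because $0\le g\le1$ and $g$ vanishes outside $\mathcal L(u)$.

For the third term, note that $-\epsilon\le J^*g\le1+\epsilon$ and $|J^*g|\in O(N)\C$. Taking positive and negative parts, write $J^*g=(1+\epsilon)g_1-\epsilon g_2$, where $0\le g_i\le1$ and $g_i\in R\,\C$ with $R=O(N/\epsilon)$. Since $R+1/\tau\le e^{1/\tau}=L^\tau$, Lemma \ref{damp} (iv) gives
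$$\langle J^*g,\dot v\rangle=\langle(1+\epsilon)g_1'-\epsilon g_2',\dot u\rangle+O(\|\dot\mu\|_1),$$
where $0\le g_i'\le1$ and $g_i'\in L^2\C$.

We combine these estimates with \eqref{mu}. In the coordinate case \eqref{three} lies between $-O(\epsilon)$ and $1+O(\epsilon)$, which gives (F2). In general it is $O(L^2)\|\dot u\|_\A$ in absolute value. This gives (F3), because $L=\exp(q^4e^{2q^4})$ and so $N+O(L^2)\le\Theta(q)$ for large $q$.\end{proof}

\section{The main result}

\begin{Thm}\label{main} There exist a Banach space $X$ with a 1-suppression unconditional basis, a nonempty weakly compact convex set $K\subset X$, and a nonexpansive map $T:K\to K$ with no fixed point.\end{Thm}

\begin{proof} Fix $m_0$ with $f(m_0)\ge q_0$. All indices $m,n$ in this proof are at least $m_0$.

\medskip
{\it The space.} Let $Y_m$ be the completion of $\ell_1(\Omega_{\ge m})$ for the norm
$$\|v\|_{(m)}=\sup\{|v(B)|:\ B\in\A_{f(m+1)}\}.$$
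Let $c_m=\prod_{j=m_0}^m(1+5/f(j))$; this sequence is bounded. Let $X$ be the space of sequences $x=(x^m)_{m\ge m_0}$ with $x^m\in Y_m$ and $\|x^m\|_{(m)}\to0$, under the norm
$$\|x\|=\sup_mc_m\|x^m\|_{(m)}.$$
Since $\A_{f(m+1)}$ is hereditary, the unit vectors form a 1-suppression unconditional basis of $Y_m$. Taken together these bases form a 1-suppression unconditional basis of $X$.

\medskip
{\it The set.} Let $K$ consist of all sequences $x=(x^m)$ with $x^m\in\Delta(\Omega_{\ge m})$ such that for every $m$:

\smallskip\noindent
(a) the restriction of $x^m$ to $\Omega_m$ equals $\xi_mp_m$ for some scalar $\xi_m$,

\noindent
(b) $x^m_{>m}\le x^{m+1}$ and $\|x^{m+1}-x^m_{>m}\|_\A\le1/f(m+1)$.

\smallskip\noindent
This set contains $0$, is convex, and is compact and metrizable for coordinatewise convergence.

For $x\in K$ let $z=\sum_k\xi_kp_k$. By (a) and (b) we have $x^m\le z_{\ge m}$. Also
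$$\sum_{k=m_0}^n\xi_kp_k+x^{n+1}=x^{m_0}+\sum_{m=m_0}^n(x^{m+1}-x^m_{>m}).$$
Hence $\|z\|_\A\le1+\sum_m1/f(m+1)\le2$, so that $z\in\mathcal Z$. If $B\in\A_{f(m+1)}$ then by \eqref{union} the set $\sigma B\cap\Omega_{\ge m}$ belongs to $\A_2$. Therefore
$$ x^m(B)\le z_{\ge m}(B)=2z_{\ge m}(\sigma B)\le4\|z_{\ge m}\|_\A.$$
By Lemma \ref{tails} (i), $\|x^m\|_{(m)}\to0$. Thus $K$ is a bounded subset of $X$.

To prove that $K$ is weakly compact it is enough to show that coordinatewise convergence $x_i\to x$ in $K$ implies weak convergence. Since $X$ is a $c_0$-sum we may check this in each $Y_m$. Sending $v\in\ell_1(\Omega_{\ge m})$ to the function $A\mapsto v(A)$ defines an isomorphic embedding of $Y_m$ in $C(\overline\A)$. So we need only check that $x_i^m(A)\to x^m(A)$ for each $A\in\overline\A$. By Lemma \ref{tails} (ii) the contribution of $A\cap\Omega_{\ge n}$ is uniformly small for large $n$. On $\Omega_{<n}$ all the vectors are dominated by $\sum_{k<n}p_k$, and dominated convergence applies.

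\medskip
{\it The map.} Let $\beta_m$ be an $f(m)$-filter on $\Delta(\Omega)$, given by Theorem \ref{filter}. We claim that for $u,u'\in\Delta(\Omega_{\ge m})$,
\begin{equation}\label{bynum} \sup_{E\subset\Omega}|(\beta_mu-\beta_mu')(E)|\le\Big(1+\frac5{f(m)}\Big)\|u-u'\|_{(m)}.\end{equation}
By continuity we may assume that $u,u'$ are supported in a finite set $F$. Then
$$(\beta_mu-\beta_mu')(E)=\langle J^*1_E,u-u'\rangle$$
for some slope $J$ of the restriction of $\beta_m$ to $\Delta(F)$. Put $q=f(m)$. By (F2) and (F3) we can write $J^*1_E=(1+1/q)G_1-G_2/q$ with $0\le G_i\le1$ and $G_i\in q\Theta(q)\C$. Since $f(m+1)\ge q^2\Theta(q)$, Lemma \ref{sample} gives
$$|\langle G_i,u-u'\rangle|\le(1+1/q)\|u-u'\|_{(m)}.$$
As $(1+2/q)(1+1/q)\le1+5/q$, the claim follows.

Define $\Lambda_m:\Delta(\Omega_{\ge m+1})\to\Delta(\Omega_{\ge m})$ by
$$\Lambda_mu=\beta_{m+1}u+(1-\|\beta_{m+1}u\|_1)\,p_m.$$
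If $y=\beta_{m+1}u-\beta_{m+1}u'$ then $\Lambda_mu-\Lambda_mu'=y-y(\Omega)p_m$. The positive and negative parts of this vector both have mass $\max(\|y^+\|_1,\|y^-\|_1)=\sup_E|y(E)|$. Hence by \eqref{bynum},
\begin{equation}\label{Lambda} c_m\|\Lambda_mu-\Lambda_mu'\|_{(m)}\le c_{m+1}\|u-u'\|_{(m+1)}.\end{equation}

For $x\in K$ define $R_nx$ by
$$(R_nx)^m=\begin{cases}\Lambda_m\Lambda_{m+1}\cdots\Lambda_nx^{n+1},&m\le n,\\ x^m,&m>n.\end{cases}$$
For $m\le n$ we have $(R_nx)^m=\Lambda_m(R_nx)^{m+1}$, so (a) and (b) hold by (F1). For $m>n$ they are inherited from $x$. Thus $R_n$ maps $K$ into $K$, and it is nonexpansive by \eqref{Lambda}. Since $K$ is closed and convex,
$$ T=\sum_{n\ge m_0}2^{m_0-n-1}R_n$$
is a nonexpansive self-map of $K$.

Suppose that $Tx=x$. The maps $R_n$ with $n<m$ do not alter the $m$th coordinate, and so
$$ x^m=\sum_{n\ge m}2^{m-n-1}(R_nx)^m\ge\tfrac12\Lambda_mx^{m+1}.$$
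We evaluate on $\Omega_m\in\A$ and use \eqref{bynum} with $u'=0$ to obtain
$$\|x^m\|_{(m)}\ge\tfrac12\big(1-\|\beta_{m+1}x^{m+1}\|_1\big)\ge\tfrac12-\|x^{m+1}\|_{(m+1)}.$$
This is impossible for large $m$, since $\|x^m\|_{(m)}\to0$.\end{proof}

\begin{Cor}\label{au} There is a Banach space which fails the weak fixed point property and is within Banach-Mazur distance $2$ of a space with a 1-unconditional basis. In particular, a space isomorphic to one with property $(au)$ need not have the weak fixed point property.\end{Cor}

\begin{proof} Every change of signs on $X$ is a difference of two contractive coordinate projections. Taking the supremum of the norm over all changes of signs therefore gives a 2-equivalent norm for which the basis is 1-unconditional. A space with a 1-unconditional basis has $(au)$.\end{proof}

Recall that a Banach space satisfies the {\it non-strict Opial condition} if $\liminf_n\|x_n\|\le\liminf_n\|x+x_n\|$ for every $x$ and every weakly null sequence $(x_n)$.

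\begin{Cor}\label{opial} The non-strict Opial condition does not imply the weak fixed point property.\end{Cor}

\begin{proof} It suffices to check the condition in $X$ for finitely supported $x$. If $P$ is the coordinate projection onto the support of $x$, then $\|Px_n\|\to0$ and $\|x_n-Px_n\|=\|(I-P)(x+x_n)\|\le\|x+x_n\|$.\end{proof}

{\bf Remark.} Consider the supremum of those $\lambda$ for which a basis with unconditional constant less than $\lambda$ guarantees the weak fixed point property. By Lin's theorem and Theorem \ref{main} it lies between $(\sqrt{33}-3)/2$ and $2$. We do not know its value.

\smallskip
{\bf Remark.} The basis of $X$ is not shrinking, since the unit vectors of $Y_m$ indexed by $\Omega_m$ span a copy of $\ell_1$. Our example therefore leaves open whether every space with a shrinking unconditional basis has the weak fixed point property. Equivalent norms extend from subspaces, so by \cite{CK} this is the same as asking whether every space isomorphic to a separable space with $(au^*)$ has it.

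\begin{thebibliography}{99}

\bibitem{Alspach} D. E. Alspach, {\it A fixed point free nonexpansive map}, Proc. Amer. Math. Soc. {\bf 82} (1981), 423--424.

\bibitem{Barroso} C. S. Barroso, {\it Every Banach space isomorphic to $c_0$ has the weak fixed point property}, preprint (2026), arXiv:2612.09234.

\bibitem{Bynum} W. L. Bynum, {\it A class of spaces lacking normal structure}, Compositio Math. {\bf 25} (1972), 233--236.

\bibitem{CJT} P. G. Casazza, W. B. Johnson and L. Tzafriri, {\it On Tsirelson's space}, Israel J. Math. {\bf 47} (1984), 81--98.

\bibitem{CK} S. R. Cowell and N. J. Kalton, {\it Asymptotic unconditionality}, Q. J. Math. {\bf 61} (2010), 217--240; arXiv:0809.2294.

\bibitem{FG} H. Fetter and B. Gamboa de Buen, {\it Properties WORTH and WORTH$^*$, $(1+\delta)$ embeddings in Banach spaces with 1-unconditional basis and wFPP}, Fixed Point Theory Appl. (2010), Art. ID 342691.

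\bibitem{FJ} T. Figiel and W. B. Johnson, {\it A uniformly convex Banach space which contains no $\ell_p$}, Compositio Math. {\bf 29} (1974), 179--190.

\bibitem{JZ} W. B. Johnson and B. Zheng, {\it A characterization of subspaces and quotients of reflexive Banach spaces with unconditional bases}, Duke Math. J. {\bf 141} (2008), 505--518.

\bibitem{Lim} T. C. Lim, {\it Asymptotic centers and nonexpansive mappings in conjugate Banach spaces}, Pacific J. Math. {\bf 90} (1980), 135--143.

\bibitem{Lin} P.-K. Lin, {\it Unconditional bases and fixed points of nonexpansive mappings}, Pacific J. Math. {\bf 116} (1985), 69--76.

\bibitem{OpenAI} OpenAI, {\it Fixed points of nonexpansive maps in reflexive Banach spaces}, preprint (September 2026), github.com/openai/math.

\bibitem{Sims} B. Sims, {\it A class of spaces with weak normal structure}, Bull. Austral. Math. Soc. {\bf 49} (1994), 523--528.

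\end{thebibliography}

\end{document}
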